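\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\ta}{\theta}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\wri}{wr}
\DeclareMathOperator{\cro}{cr}

\title{Long twisted rods form plies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study closed, unknotted, impenetrable elastic rods of fixed thickness, in the limit of large length at fixed link per unit length. A long-standing conjecture states that the global energy minimizer is a ply (a double helix) with one loop at each end. We prove this for every sufficiently small link density, with no assumption on the shape of the rod or on its contact set, and we identify the ply angle and the limiting energy per unit length exactly. For large link density the statement is false.

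The proof combines knot theory (a state sum for the HOMFLYPT polynomial) with variational arguments (calibration, cutting and pasting). Its central step is a sharp inequality between the writhe and the bending energy of a thick curve.

\smallskip\noindent
\textbf{Keywords:} elastic rods, self-contact, supercoiling, writhe, HOMFLYPT polynomial.
\end{abstract}

\section{Introduction}

A closed elastic rod that is twisted far enough relieves its twist by winding around itself. The resulting double helix, called a ply or plectoneme, is familiar from cables and from DNA. Its mechanics has been worked out by Fraser and Stump~\cite{FS}, Coleman and Swigon~\cite{CS}, and Thompson, van der Heijden and Neukirch~\cite{THN}. On the analytical side, impenetrable minimizers exist in every knot class~\cite{GMSM}, and their Euler--Lagrange equations are known~\cite{SM}. For many knot classes the minimizing shape has been identified in the absence of twist and in the limit of vanishing thickness~\cite{GRM,Miura,RM}.

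These results do not explain why a twisted rod should select a ply. Van der Heijden, Peletier and Planqu\'e~\cite{HPP} record the long-standing conjecture that the global minimizer for a long closed rod under constant twist is a ply with two end loops. They point out that the pitch angle can be computed once this structure is assumed, and that the real problem is to derive the structure. Their own analysis concerns a reduced model, in which the rod lies on a cylinder.

In this paper we treat the three-dimensional problem. Take the radius and the bending stiffness of the rod equal to one, and let $\beta>0$ be its torsional stiffness. For length $L$ and link $\sigma L/2\pi$, minimizing over the distribution of twist leaves the functional
\begin{equation}\label{energy}
\mathcal E(\gamma)=\frac12\int_\gamma\kappa^2\,ds+\frac{\beta L}2\Bigl(\sigma-\frac{2\pi\Wr(\gamma)}L\Bigr)^2 .
\end{equation}
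Here $\gamma$ is the centerline, $\kappa$ its curvature and $\Wr$ its writhe. We minimize $\mathcal E$ over unknotted closed curves of length $L$ and thickness at least one. By reflection we may assume that the link density $\sigma$ is positive. We keep $\sigma$ and $\beta$ fixed and let $L\to\infty$.

The main difficulty is that writhe is non-local. The general upper bound for the writhe of a thick curve has order $L^{4/3}$~\cite{CDG}, and knotted bundles of many strands store writhe far more cheaply than a ply does. A proof therefore has to make quantitative use of the knot type. This leads to the following questions.
\begin{enumerate}
\item How much writhe can a thick unknot carry at given bending energy?
\item What is the minimal energy per unit length?
\item Is a minimizer made of plies, rather than coils or larger bundles?
\item Can the ply branch, or open up somewhere along its length?
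\end{enumerate}

\section{Results}

Define $\ta\in(0,\pi/4)$ and $M>0$ by
\begin{equation}\label{angle}
\sigma=\sin\ta\cos\ta+\frac M\beta,\qquad M=\frac{2\sin^3\ta\cos\ta}{\cos2\ta}.
\end{equation}
These are the classical relations for the angle and the twisting moment of a uniform balanced ply~\cite{THN}. Small $\sigma$ implies small $\ta$, whatever the value of $\beta$.

The main result (Theorem~\ref{main}) proves the conjecture for all $\sigma$ below an absolute constant. For $L$ large, every global minimizer has the following properties.
\begin{itemize}
\item It consists of one unbranched ply and exactly two end loops, each of length at most $10\ta^{-2}$.
\item Along the entire ply, the distance between the strands is close to the contact distance $2$, and the angle between them is close to $2\ta$.
\item The mean square deviations of this distance, this angle, and the curvature from their values in the uniform ply are $O(1/L)$.
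\item Its energy is $L\bigl(\frac12\sin^4\ta+M^2/2\beta\bigr)$, up to an error between $0$ and $26\ta^2$.
\end{itemize}
Although $\sigma$ has to be small, it does not tend to zero, and the limiting angle and energy are exact.

The first question is answered by Theorem~\ref{ineq}, which holds in every knot type. For a thick unknot and small $\ta$ it implies that
\begin{equation}\label{sharp}
\frac1L\int_\gamma\kappa^2\le\sin^4\ta\quad\Longrightarrow\quad 2\pi|\Wr(\gamma)|<L\sin\ta\cos\ta .
\end{equation}
Long plies show that the right-hand side is optimal as $L\to\infty$.

The knot type enters through Theorem~\ref{pairing}. If a diagram of an unknot is cut into $N$ monotone arcs, then up to an error $O(N)$ its writhe is bounded by the crossings within a family of \emph{disjoint pairs} of subarcs. Each piece of the rod thus has at most one partner that matters, and the problem reduces to one about two strands. As a by-product, an unknotted polygon with $N$ edges has writhe $O(N)$.

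Finally, a smallness condition is necessary: for large $\sigma$ a toroidal coil beats every ply (Section~\ref{large}). We do not locate the transition, and we do not compute the smallness constant. Nor do we claim that the axis of the ply is straight, or describe exactly where the strands touch.

\section{Problem setting}

\subsection{Thickness, twist and writhe}

A $C^{1,1}$ curve is called \emph{thick} if $\kappa\le1$, and if any two points that are at least $\pi$ apart along the curve are at least $2$ apart in space. For closed curves this is the usual condition that the thickness be at least one; see~\cite{CKS} and~\cite[Lemmas 2 and 3]{RS}. Minimizers of~\eqref{energy} exist by the direct method~\cite{GMSM}.

Let $\Gamma$ be an embedded closed curve, piecewise $C^{1,1}$ and without cusps. Almost every projection of $\Gamma$ is a knot diagram $D$, and $\Wr(\Gamma)$ is the average over all directions of the signed crossing number $\wri(D)$. Let $\nu$ be a Lipschitz unit normal field that is normal to both tangents at each corner. The C\u alug\u areanu--White--Fuller formula~\cite{Fuller} states that
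\begin{equation}\label{CWF}
2\pi\Lk(\Gamma,\nu)=\Tw(\Gamma)+2\pi\Wr(\Gamma),\qquad \Tw=\int(\nu\times\nu')\cdot T .
\end{equation}
Here $T$ is the unit tangent, and $\Lk$ is the linking number of $\Gamma$ with its push-off along $\nu$. Corners make no contribution, since they can be rounded in the plane normal to $\nu$.

\subsection{The uniform ply and the reduced energy}

Coordinates $(x,z)\in\R\times\mathbb C$ will always be orthonormal and left-handed. The \emph{uniform ply} consists of the graphs $z_1=-e^{ix\tan\ta}$ and $z_2=e^{ix\tan\ta}$. The squared distance between points on different strands with axial offset $h$ is $h^2+2+2\cos(h\tan\ta)\ge4$. The strands have curvature $k$, and the direction of the chord between them has twist $-\sin\ta\cos\ta$ per unit length of each strand. Here and below
\[
k=\sin^2\ta,\qquad f=M\sin\ta\cos\ta-\frac{k^2}2,\qquad F=f-\frac{k^2}2=\frac{k^2}{\cos2\ta}.
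\]
Note that $M=k\tan2\ta$. As $\ta\to0$ we have $M\sim2\ta^3$, $f\sim\frac32\ta^4$ and $F\sim\ta^4$.

For an arc $A$ and a closed curve $\gamma$ define
\[
E(A)=\int_A\Bigl(\frac{\kappa^2}2+f\Bigr)ds,\qquad G(\gamma)=E(\gamma)-2\pi M\Wr(\gamma).
\]
Expanding the square in~\eqref{energy} gives
\begin{equation}\label{split}
\mathcal E(\gamma)=L\Bigl(\frac{k^2}2+\frac{M^2}{2\beta}\Bigr)+G(\gamma)+\frac\beta{2L}\bigl(2\pi\Wr(\gamma)-L\sin\ta\cos\ta\bigr)^2 .
\end{equation}
On the uniform ply $E+M\Tw=0$. The length and the total curvature of any arc satisfy
\begin{equation}\label{control}
|A|\le E(A)/f,\qquad \TC(A)\le E(A)/\sqrt{2f},\qquad \TC(A)^2\le2|A|\,E(A).
\end{equation}
In particular, an arc whose end tangents are nearly opposite has $E(A)\ge\ta^2$.

\subsection{Conventions}

We first choose a small $\ep>0$, then a large $\Lambda$, and finally we require $\ta$ to be small. The letter $C$ denotes absolute constants, $c_\ep$ and $C_\ep$ are positive and depend only on $\ep$, and $C_\Lambda$ depends on $\ep$ and $\Lambda$. The symbol $o(1)$ refers to $\ta\to0$ with $\ep$ and $\Lambda$ fixed. All estimates are uniform in the curve and in its length. Graphs over the $x$-axis are often regarded as functions of $\xi=\ta x$; dots and $H^2$-norms refer to this variable.

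\section{Writhe is carried by pairs of arcs}

Let $P$ be the HOMFLYPT polynomial, normalized by $aP(K_+)-a^{-1}P(K_-)=zP(K_0)$ and $P(\text{unknot})=1$. For a link $K$ with components $K_j$ and total linking number $\lambda$, set
\[
P_0(K)=a^{-2\lambda}\prod_jP(K_j)\big|_{z=0},\qquad \mu(K)=\deg_aP_0(K),
\]
where $\deg$ is the highest exponent. This Laurent polynomial equals $1$ at $a=1$, and $\mu(\text{unknot})=0$. For an $n$-component link, the term of lowest order in $z$ in $P(K)$ is $((a-a^{-1})/z)^{n-1}P_0(K)$~\cite{LM}. Hence
\begin{equation}\label{skein}
a^{-2}P_0(K_-)=P_0(K_+)+(a^{-2}-1)P_0(K_0)
\end{equation}
at a self-crossing of a component. At a crossing between different components the last term is absent.

For a diagram $D$ of a knot $K$ put $Q(D)=a^{\wri(D)}P_0(K)$, so that $\deg Q(D)=\wri(D)+\mu(K)$. Then~\eqref{skein} becomes
\begin{equation}\label{skeinQ}
Q(D_+)-Q(D_-)=(a-a^{-1})\,Q(D_1)\,Q(D_2),
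\end{equation}
where $D_1$ and $D_2$ are the diagrams of the two components of the smoothing.

The Morton--Franks--Williams inequality~\cite{Morton,FW} bounds $\deg Q(D)$ by the number of Seifert circles. That number can be large even when no strands wind around each other, and we need a bound that respects cancellation. We start from the lowest-order part of Jaeger's state model~\cite{Jaeger,CP}; the role of non-interlaced chords in $P_0$ also appears in~\cite{Ito}. We include the short proof.

Fix a base point on $D$, and view each crossing $c$ as a chord of the parameter circle. Let $s_c$ be its sign, and let $\delta_c$ be the sign it would have if the branch met first were on top. A \emph{state} is a set $S$ of pairwise non-interlaced chords. We write $c\parallel S$ if $c\notin S$ and $c$ is interlaced with no chord of $S$.

\begin{lemma}\label{statesum}
$\displaystyle Q(D)=\sum_S\ \prod_{c\in S}(a^{s_c}-a^{\delta_c})\prod_{c\parallel S}a^{\delta_c}$.
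\end{lemma}

\begin{proof}
If $s_c=\delta_c$ for all $c$, then $D$ is descending and both sides equal $a^{\wri(D)}$. Otherwise choose $c$ with $s_c\ne\delta_c$ and switch it to obtain $D'$. By~\eqref{skeinQ},
\[
Q(D)=Q(D')+(a^{s_c}-a^{\delta_c})Q(D_1)Q(D_2).
\]
The sum obeys the same recursion. Indeed, the states without $c$ give the sum for $D'$, and the chords not interlaced with $c$ are exactly the crossings of $D_1$ and $D_2$, which inherit their ordering from $D$. Now use induction on the number of crossings, and then on the number of crossings with $s_c\neq\delta_c$.
\end{proof}

For disjoint arcs $I,J$ of the knot, let $\cro(I,J)$ be the sum of the signs of the crossings between them. We call a family of pairs of arcs a \emph{pairing} if all the arcs are disjoint and no pair separates the two arcs of another pair on the parameter circle.

\begin{theorem}\label{pairing}
Let a knot diagram $D$ be divided into $N$ arcs, on each of which a linear height function is strictly monotone. Then there is a pairing $(I_j,J_j)$ with at most $2N$ pairs, each consisting of a subarc of an ascending arc and a subarc of a descending arc, such that
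\[
\deg Q(D)\le\sum_j\cro(I_j,J_j)+CN .
\]
\end{theorem}

\begin{proof}
Call two chords of a state $S$ equivalent if they join the same two arcs. No chord joins an arc to itself. The classes are therefore the edges of a simple outerplanar graph on $N$ vertices, and there are at most $2N$ of them. Two crossings between arcs that both ascend, or both descend, are interlaced. A class with several chords thus joins an ascending arc to a descending one, and all crossings between those two arcs are parallel chords.

Let $S^\circ$ consist of the two extreme chords of each class (or its only chord), so that $|S^\circ|\le4N$. For each class with several chords, let $I_j,J_j$ be the open subarcs between the extreme ones. These form a pairing. We group the states in Lemma~\ref{statesum} according to $S^\circ$, and bound the degree of each group.

A chord $c\parallel S^\circ$ with one end in $I_j\cup J_j$ has both ends there, and so is a crossing between $I_j$ and $J_j$. Call such chords inner. The states of the group are obtained by adding an arbitrary set of inner chords to $S^\circ$, and this choice does not affect the condition $c\parallel S$ for any other chord. Summing over it, each inner chord contributes the factor $a^{\delta_c}+(a^{s_c}-a^{\delta_c})=a^{s_c}$. Together the inner chords contribute degree $\sum_j\cro(I_j,J_j)$. The chords of $S^\circ$ contribute at most $4N$.

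Smooth $D$ at the crossings in $S^\circ$. The remaining chords $c\parallel S^\circ$ are the self-crossings of the resulting closed curves, other than the curves $I_j\cup J_j$. For each such curve Whitney's formula~\cite{Whitney,Polyak} gives $\sum\delta_c=\pm(\mathrm{rot}-2\,\mathrm{ind})$, where $\mathrm{rot}$ is the rotation number and $\mathrm{ind}$ is the mean of the winding numbers on the two sides of the base point. If the curve consists of $n$ monotone arcs, then $|\mathrm{rot}|\le n$ and $|\mathrm{ind}|\le n/2$. The curves contain at most $N+2|S^\circ|\le9N$ monotone arcs in all, which concludes the proof.
\end{proof}

Two straight edges cross at most once. Averaging over directions and reflecting, we obtain:

\begin{corollary}
An unknotted polygon with $N$ edges has $|\Wr|\le CN$.
\end{corollary}

The next lemma converts crossing numbers into winding angles.

\begin{lemma}\label{winding}
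Let $I,J$ be disjoint arcs of a space curve whose projections ascend and descend, respectively. Suppose that they are $C^1$ graphs $z_1,z_2$ over some $x$-axis. Let $\Delta\phi$ be the increment of $\arg(z_2-z_1)$ over their common $x$-interval, or zero if there is none.
\begin{enumerate}
\item If $x$ increases along $I$ and decreases along $J$, then $|\cro(I,J)-\Delta\phi/\pi|\le C$.
\item If $x$ increases along both, then $|\cro(I,J)|\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y$ be the height function. For a projection direction $d$ in the plane $y=0$, the crossing number counts, with signs, how often the chord between points of equal height is parallel to $d$. It therefore varies by at most $2$ as $d$ varies in this plane. For $d$ in the plane $x=0$ the same reasoning shows that it is within $1$ of $\pm\Delta\phi/\pi$, with the plus sign in the first case. The two planes have a direction in common, which we may take to be generic after tilting the $x$-axis arbitrarily little. This proves the first statement.

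In the second case, the $y$-component of the chord at level $x$ is strictly monotone in $x$. Hence $z_2-z_1$ meets a certain line through the origin at most once, and $|\Delta\phi|\le2\pi$.
\end{proof}

\section{Cutting the rod into cells}

In this section and the next two, $\gamma$ is any thick closed curve. Applied directly to $\gamma$, Theorem~\ref{pairing} would leave an error proportional to $L$. To avoid this we first cut out the parts that already resemble a ply.

\begin{definition}
A \emph{regular segment} is a pair of arcs of $\gamma$ that, in suitable coordinates, are oppositely oriented graphs over $|\xi|\le10$ with
\begin{equation}\label{regular}
\|z_1+e^{i\xi}\|_{H^2}+\|z_2-e^{i\xi}\|_{H^2}\le\ep .
\end{equation}
Its \emph{band} is the union of the chords $[z_1(\xi),z_2(\xi)]$ for $|\xi|\le5$, and its \emph{rung} is the chord at $\xi=0$. Its \emph{sleeve} is obtained by widening each chord of the band by $1/2$ within its own plane $x=\mathrm{const}$.
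\end{definition}

Fix a maximal family $\X$ of regular segments with pairwise disjoint arcs. The chords of a band have length at most $2+C\ep$. A point at distance at least $2$ from both ends of such a chord is at distance at least $\sqrt3-C\ep$ from the chord. Likewise two such chords are at least $\sqrt2-C\ep$ apart if their ends are at least $2$ apart. By thickness, the sleeves are therefore disjoint, and each meets $\gamma$ only in its own two strands.

\begin{lemma}\label{contains}
Two oppositely oriented arcs of $\gamma$ that satisfy~\eqref{regular} on the longer interval $|\xi|\le40$ contain a member of $\X$, one strand in each arc.
\end{lemma}

\begin{proof}
By maximality, the part $|\xi|\le10$ meets a strand of some member of $\X$. That strand then lies in $|\xi|\le31$, and the foot $\gamma(s)$ of the rung on it lies in $|\xi|\le21$. By~\eqref{regular} for the member, the other foot is within $C\ep$ of $\frac12\bigl(\gamma(s+\pi/\ta)+\gamma(s-\pi/\ta)\bigr)$. By~\eqref{regular} for the long arcs, so is the point of the second arc opposite $\gamma(s)$. By thickness these two points are less than $\pi$ apart along $\gamma$. Hence the second strand lies in the second arc.
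\end{proof}

Call $S\subset\X$ \emph{admissible} if its rungs are pairwise non-interlaced. They then divide $\gamma$ into $|S|+1$ closed curves, the \emph{cells}, which consist of arcs of $\gamma$ and rungs. Each rung belongs to two cells, and the cells are the vertices of a tree. Moving the two copies of each rung slightly apart in its band gives a link $\gamma_S$.

Among the admissible sets that maximize $\mu(\gamma_S)$, \emph{we fix one of largest cardinality}. For a cell $\Gamma$ let $n(\Gamma)$ be the number of its rungs, and put
\[
E(\Gamma)=E(\Gamma\cap\gamma),\qquad W(\Gamma)=\Wr(\Gamma)+\mu(\Gamma).
\]
The point of this choice is that the regular segments left inside a cell may be untwisted once at no cost.

\begin{lemma}\label{switch}
Let $D$ be the diagram of a cell $\Gamma$ in a generic direction $d$. Let $Y$ be the set of those members of $\X\setminus S$ with both strands in $\Gamma$ whose axis makes an angle at least $\ta^{1/2}$ with $\pm d$. Each member of $Y$ has a positive crossing between its strands such that switching all these crossings gives a diagram $D'$ with $\deg Q(D')=\deg Q(D)$.
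\end{lemma}

\begin{proof}
Consider a member of $Y$, and slice it by the parallel planes that contain $d$ and the direction perpendicular to both $d$ and the axis. Compared with the planes $x=\mathrm{const}$, this shifts the points of the strands by at most $C\ta^{1/2}$ in $\xi$. The strands thus project to a two-strand braid, and they have a positive crossing in $|\xi|\le2$ whose connecting segment lies in the sleeve. Since the strands are oppositely oriented, smoothing this crossing produces two unknotted, unlinked caps in the sleeve. Up to isotopy this is the same as cutting at the rung.

Let $\gamma_S'$ be $\gamma_S$ with these crossings switched. Applying~\eqref{skein} at each of them gives
\[
a^{-2|Y|}P_0(\gamma_S')=\sum_Z(a^{-2}-1)^{|Z|}P_0(\gamma_{S\cup Z}),
\]
where $Z$ runs over the subsets of $Y$ for which $S\cup Z$ is admissible. By the choice of $S$, the term $Z=\emptyset$ has strictly larger degree than the others. Hence $\mu(\gamma_S')=\mu(\gamma_S)+2|Y|$. The switches change neither the other components nor the linking numbers, so they raise $\mu(\Gamma)$ by $2|Y|$. They lower $\wri(D)$ by the same amount.
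\end{proof}

\begin{definition}
A cell is \emph{simple} if $n(\Gamma)=2$ and $E(\Gamma)\le\Lambda\ta^3$, and \emph{exceptional} otherwise. A \emph{leaf} is a cell with $n(\Gamma)=1$. A \emph{chain} is the pair of arcs of $\gamma$ formed by a maximal sequence of adjacent simple cells.
\end{definition}

Let $E_*$ be the sum of $E(\Gamma)$ over the exceptional cells. A leaf has $E(\Gamma)\ge\ta^2$, and so has the only cell if $S=\emptyset$. In a tree, the degrees different from $2$ add up to at most four times the number of leaves. Therefore
\begin{equation}\label{tree}
E_*\ge\ta^2,\qquad \ta^3\sum_{\rm exc}n(\Gamma)\le CE_*/\Lambda .
\end{equation}
The number of chains is at most $\sum_{\rm exc}n(\Gamma)$.

By~\eqref{control}, the two arcs of a simple cell are graphs over a common axis, with slopes at most $C_\Lambda\ta$ and mutual distance between $2$ and $C_\Lambda$. Take the chords perpendicular to this axis, and tilt them gradually by at most $C_\Lambda\ta$ so that they agree with the rungs at the ends. They sweep out an embedded disc bounded by the cell, which is therefore unknotted. We call these chords its \emph{rulings}. Other parts of $\gamma$ may pierce the disc.

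We now define a normal field $\nu$ on the union of $\gamma$ and the rungs of $S$. At the foot of a rung or ruling, $\nu$ has the direction of $T\times e$, where $e$ points along the chord away from the foot. Along a rung $\nu$ turns through the small angle, at most $C\ta$, between its end values. Elsewhere $\nu$ is arbitrary.

\begin{lemma}\label{decomp}
$\displaystyle 2\pi\bigl(\Wr(\gamma)+\mu(\gamma)\bigr)\le\sum_{\rm exc}\bigl(2\pi W(\Gamma)+C\ta\,n(\Gamma)\bigr)-\sum_{\rm chains}\Tw$.
\end{lemma}

\begin{proof}
As a cycle, $\gamma$ is the sum of its cells. The linking number of one cycle with the push-off of another is bilinear, so
\begin{equation}\label{bilinear}
\Lk(\gamma,\nu)=\sum_\Gamma\Lk(\Gamma,\nu)+2\lambda,
\end{equation}
where $\lambda$ is the total linking number of $\gamma_S$. The choice of $S$ gives $\mu(\gamma)\le\mu(\gamma_S)=\sum_\Gamma\mu(\Gamma)-2\lambda$. For a simple cell $\mu(\Gamma)=0$, and $\Lk(\Gamma,\nu)=0$ because $\nu$ is transversal to its disc. Add the two relations, and apply~\eqref{CWF} to $\gamma$ and to the exceptional cells. The twist of the arcs in these cells cancels, leaving the twist of their rungs and of the chains.
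\end{proof}

\section{The energy of a chain}

We now show that no chain does better than the uniform ply, apart from boundary terms. Orient both strands of a chain away from its first rung, and let $T_1,T_2$ be their tangents. For points $\gamma_1,\gamma_2$ on the two strands write
\[
\gamma_2-\gamma_1=2\rho e,\quad |e|=1,\qquad m=\tfrac12(T_1+T_2),\quad w=\tfrac12(T_2-T_1),\qquad b=e\cdot m,\quad p=e\cdot w .
\]
Start the two points at the feet of the first rung, and move them with speeds $v_1=1+b$ and $v_2=1-b$ until one strand is exhausted. This rule slows down the point that is ahead. A prime denotes the derivative with respect to the time $t$ of this motion, and $\partial_s$ the derivative with respect to arclength. Put
\[
R_1=\partial_sT_1-ke,\qquad R_2=\partial_sT_2+ke,\qquad |R|^2=|R_1|^2+|R_2|^2 .
\]
Let $\chi=-(e\times w)\cdot m$, and let $q=\pm|w-pe|$, with the minus sign if $\chi<0$. The quantity
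\[
\Phi=\int\Bigl(|R|^2+\frac{\ta^4(\rho-1)+\ta^2(q-\sin\ta)^2}\rho\Bigr)dt
\]
vanishes on the uniform ply.

\begin{lemma}\label{chain}
Every chain satisfies $E+M\Tw\ge\frac14\Phi-C\ep\ta^3$.
\end{lemma}

\begin{proof}
\emph{Kinematics.} Thickness gives $\rho\ge1$, since both paths along $\gamma$ between the two points pass through half a regular segment. We have $m\cdot w=0$, $|m|^2+|w|^2=1$, and
\[
(\rho e)'=w-bm,\qquad w'=-ke+O(|R|),\qquad m'=kbe+O(|R|).
\]
It follows that
\begin{gather}
\rho'=p-b^2,\qquad e'\cdot w=\frac{q^2+pb^2}\rho,\qquad p'=\frac{q^2+pb^2}\rho-k+O(|R|),\label{kin}\\
b'=-\Bigl(\frac{|m|^2+p-b^2}\rho-k\Bigr)b+O(|R|).\label{damp}
\end{gather}
Let $h$ be the signed arclength from the end of the ruling through $\gamma_1$ to the point $\gamma_2$. As long as $|h|\le1$, we have $\rho\le C_\Lambda$, $|w|\le C_\Lambda\ta$ and $|b-h/2\rho|\le C_\Lambda\ta$. The bracket in~\eqref{damp} is then at least $1/C_\Lambda$, and the integral of $|R|$ over any unit interval is at most $C_\Lambda\ta^{3/2}$. Since $h=0$ initially, we find for all $t$ that
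\begin{equation}\label{bsmall}
|b|+|h|+|e'|\le C_\Lambda\ta,\qquad\text{and}\qquad \int b^2\le C_\Lambda(\ta^2+\Phi).
\end{equation}
The motion thus leaves out an arc of length $o(1)$ only, and $e$ stays within $o(1)$ of the rulings. Up to $o(1)$, the total twist may therefore be computed from the normal projection of $e$.

By~\eqref{kin} and an integration by parts,
\begin{equation}\label{parts}
\int p^2=\bigl[p(\rho-1)\bigr]-\int p'(\rho-1)+\int pb^2 .
\end{equation}
Since $|p'|\le C_\Lambda\ta^2+C|R|$, this gives
\begin{equation}\label{psmall}
\ta^2\int p^2\le C_\Lambda(\ta^3+\Phi).
\end{equation}

\emph{Calibration.} The integrand of $E$ equals
\[
\tfrac12\sum v_j|R_j|^2+2F-2k\,e\cdot w'=\tfrac12\sum v_j|R_j|^2+2F+2k\,\frac{q^2+pb^2}\rho-2kp' .
\]
The twist rate of the projection of $e$ along strand $j$ is
\begin{equation}\label{twist}
\frac{(e\times e')\cdot T_j-(e\cdot T_j)\,(e\times T_j')\cdot T_j}{1-(e\cdot T_j)^2}.
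\end{equation}
Here $e\cdot T_j=b\mp p$, $e\times T_j'=v_j\,e\times R_j$, and $(e\times e')\cdot(T_1+T_2)=-2\chi/\rho$. The integrand of $E+M\Tw$ is therefore
\[
\tfrac12\sum v_j|R_j|^2+2F\,\frac{\rho-1}\rho+\frac{2H}\rho-2kp'+r,\qquad H=F+kq^2-M\chi,
\]
with a remainder
\[
|r|\le\tfrac1{10}|R|^2+C_\Lambda(\ta^3b^2+\ta^4p^2).
\]
By~\eqref{bsmall} and~\eqref{psmall}, the last term integrates to $o(1)(\ta^3+\Phi)$. The term $2kp'$ integrates to at most $C\ep\ta^3$ in absolute value, because $|p|\le C\ep\ta$ at both ends by~\eqref{regular}.

It remains to show that $H\ge\frac k2(q-\sin\ta)^2$. If $\chi<0$, then $H\ge k\sin^2\ta+kq^2$, which suffices. If $\chi\ge0$, write $q=\sin\psi$ with $\psi$ small. Then $\chi\le q|m|\le\sin\psi\cos\psi$, and
\[
H\ge F+k\sin^2\psi-M\sin\psi\cos\psi=\frac k{\cos2\ta}\sin^2(\psi-\ta).
\]
This proves the lemma.
\end{proof}

\section{The writhe inequality}

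In contrast to a chain, an exceptional cell wastes a fixed fraction of its energy. The proof uses a small-slope model for two strands, of the kind that arises in the asymptotics of loose knots~\cite{CAN}.

\begin{lemma}\label{exceptional}
Every exceptional cell $\Gamma$ has a pairing by arcs of $\Gamma\cap\gamma$, called its \emph{active pairs}, whose total energy $E_{\rm act}$ satisfies
\begin{equation}\label{waste}
2\pi M\,W(\Gamma)\le(1-c_\ep)E_{\rm act}+C\bigl(\ta^3n(\Gamma)+E(\Gamma)/\Lambda\bigr).
\end{equation}
Each active pair consists of two oppositely oriented graphs over a common $\xi$-interval of length at least $1/C_\Lambda$, with $H^2$-norms at most $C_\Lambda$.
\end{lemma}

\begin{proof}
\emph{Choice of a diagram.} Put $N_0=n(\Gamma)+E(\Gamma)/(\Lambda\ta^3)\ge1$. Divide $\Gamma$ into at most $CN_0$ pieces, each of which is a rung or an arc with $E\le\Lambda\ta^3$. By~\eqref{control}, each piece has length at most $\Lambda/\ta$ and total curvature at most $\Lambda\ta$.

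Choose a projection direction and a perpendicular height direction uniformly at random. The mean of $\deg Q(D)$ is $W(\Gamma)$. The mean number of local extrema of the height is $\TC(\Gamma)/\pi\le CN_0$~\cite{Milnor}. At most $E(\Gamma)/\ta^3$ members of $\X$ lie in $\Gamma$, and each fails the angle condition of Lemma~\ref{switch} with probability at most $\ta$. The mean number of failures is thus at most $N_0$.

Subdivide the pieces at the extrema, and apply Theorem~\ref{pairing} to the switched diagram $D'$ of Lemma~\ref{switch}. By averaging, for some choice of directions we obtain a pairing with
\begin{equation}\label{averaged}
W(\Gamma)\le\sum_j\bigl(\cro(I_j,J_j)-2n_j-C_0\bigr)+CN_0 .
\end{equation}
Here $\cro$ refers to $D$, and $n_j$ is the number of members of $\X$ with one strand in $I_j$ and one in $J_j$. The absolute constant $C_0$ may be taken as large as we like, at the expense of $C$, because the mean number of pairs is at most $CN_0$.

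\emph{Inactive pairs.} Consider one pair $(I,J)$, and choose tangents $t_I,t_J$ of the two arcs. If the angle between $t_I$ and $-t_J$ exceeds $2\Lambda\ta$, then the coordinate along $t_I+t_J$ increases on both arcs, and $\cro(I,J)\le C$ by Lemma~\ref{winding}. Otherwise take the $x$-axis along $t_I$. Both arcs are graphs with slopes at most $4\Lambda\ta$, and $\cro(I,J)\le\Delta\phi/\pi+C$.

If both arcs lie in rungs, they cross at most once. If just one does, the other avoids the sleeve of that rung, in which $\gamma$ is nearly perpendicular to the rung; then $\Delta\phi=o(1)$. We drop all these pairs from~\eqref{averaged}, together with those for which $\Delta\phi\le\pi$.

The remaining pairs, restricted to their common $x$-interval, are the active ones. Write $u=\frac12(z_2-z_1)=\rho e^{i\phi}$ and $z_0=\frac12(z_1+z_2)$. Points with nearly opposite tangents are at least $\pi-o(1)$ apart along $\gamma$, so $\rho\ge1-o(1)$. Moreover $|\dot u|\le4\Lambda$, the $\xi$-interval has length at most $\Lambda$, and $u$ winds by more than $\pi$. Hence the interval has length at least $1/C_\Lambda$, and $|u|\le C_\Lambda$. After a translation the $H^2$-bounds follow.

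\emph{Active pairs.} The scaled energy of an active pair is
\begin{equation}\label{paraxial}
\mathcal A:=\ta^{-3}\bigl(E(I)+E(J)\bigr)=\int g\,d\xi+o(1),\qquad g=|\ddot u|^2+|\ddot z_0|^2+3 .
\end{equation}
Call the interval between the first and the last point with $|\dot u|\le4$ the core; it may be empty. Outside the core there are at most two intervals. The angle that a plane arc subtends at a point is at most $\pi$ plus its total curvature. On each outer interval this gives
\[
4\Delta\phi\le4\pi+\int|\ddot u|\le4\pi+\frac12\int g .
\]
On the core we use the identity
\[
g-4\dot\phi+2\ddot\rho=|\ddot u+e^{i\phi}|^2+|\ddot z_0|^2+2(\rho-1)\dot\phi^2+2(\dot\phi-1)^2 .
\]
Let $\mathcal D$ be the right-hand side with $|\rho-1|$ in place of $\rho-1$; this changes its integral by $o(1)$. Since $|\dot\rho|\le4$ at the ends of the core,
\begin{equation}\label{deficit}
\mathcal A-4\Delta\phi\ge\frac12\int_{\rm outside}g+\int_{\rm core}\mathcal D-C .
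\end{equation}

Divide the core into intervals of length $100$ and a remainder. Suppose that $\int\mathcal D$ is small on one of these intervals. Then $\phi$ is uniformly close to $\xi+\phi_0$ for some constant $\phi_0$, so that $u-e^{i(\xi+\phi_0)}$ is close in $H^2$ to an affine function. That function is small, because $\rho$ is close to $1$ outside a set of small measure. Also $z_0$ is close in $H^2$ to an affine function. Take the graph of the latter as a new axis; this is a rotation by at most $C_\Lambda\ta$, and agrees with subtracting the affine function up to errors $o(1)$. If $\int\mathcal D\le c_\ep$, Lemma~\ref{contains} now shows that the interval contains a member of $\X$.

The core therefore has length at most $100\bigl(1+n_j+c_\ep^{-1}\int_{\rm core}\mathcal D\bigr)$. As $g\le2\mathcal D+5$, it follows from~\eqref{deficit} that $\mathcal A\le C_\ep(\mathcal A-4\Delta\phi+n_j+C)$. In other words,
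\[
4\Delta\phi-n_j\le(1-c_\ep)\mathcal A+C .
\]
Since $M\sim2\ta^3$ and $\Delta\phi\le C_\Lambda$, for $C_0$ large this yields
\[
2\pi M\bigl(\cro(I_j,J_j)-2n_j-C_0\bigr)\le(1-c_\ep)\ta^3\mathcal A .
\]
Inserting this in~\eqref{averaged} proves~\eqref{waste}.
\end{proof}

\begin{theorem}\label{ineq}
There are $\ta_0,c>0$ such that for $0<\ta<\ta_0$ every thick closed curve $\gamma$, of any length and any knot type $K$, satisfies
\[
2\pi M\bigl(\Wr(\gamma)+\mu(K)\bigr)\le\frac12\int_\gamma\kappa^2\,ds+fL-c\,\ta^2 .
\]
\end{theorem}

\begin{proof}
Lemmas~\ref{decomp} and~\ref{chain} give
\begin{equation}\label{lower}
G(\gamma)-2\pi M\mu(K)\ge\sum_{\rm exc}\bigl(E(\Gamma)-2\pi MW(\Gamma)-C\ep\ta^3n(\Gamma)\bigr)+\frac14\sum_{\rm chains}\Phi .
\end{equation}
By~\eqref{waste} and~\eqref{tree}, the right-hand side is at least
\begin{equation}\label{lower2}
(c_\ep-C/\Lambda)E_*\ge\tfrac12c_\ep E_*\ge\tfrac12c_\ep\ta^2
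\end{equation}
when $\Lambda$ is large.
\end{proof}

Applying the theorem to an unknot and to its mirror image proves~\eqref{sharp}.

\section{Minimizers are plies}

\begin{theorem}\label{main}
For every $\eta>0$ there is $\sigma_0>0$ with the following property. Let $\beta>0$ and $0<\sigma<\sigma_0$, define $\ta$ and $M$ by~\eqref{angle}, and let $L\ge L_0(\eta,\beta,\sigma)$. Then every minimizer $\gamma$ of $\mathcal E$ among thick unknots of length $L$ consists of two strands and two loops, in alternating order, and the following hold.
\begin{enumerate}
\item Each loop has length at most $10\ta^{-2}$ and total curvature at most $5\pi/2$.
\item The strands have parametrizations $\gamma_1(t),\gamma_2(t)$ over a common interval, running from one loop to the other with speeds in $[1-\eta,1+\eta]$. Writing $\gamma_2-\gamma_1=2\rho e$ with $|e|=1$, and $2\alpha$ for the angle between the tangents $T_1,T_2$, we have for every $t$
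\[
1\le\rho\le1+\eta,\qquad|\alpha-\ta|\le\eta\ta,\qquad e\cdot(T_1\times T_2)>0 .
\]
\item The total deviation from the uniform ply is bounded independently of $L$:
\[
\int\Bigl(|\partial_sT_1-e\sin^2\ta|^2+|\partial_sT_2+e\sin^2\ta|^2+\ta^4(\rho-1)+\ta^2(\alpha-\ta)^2\Bigr)dt\le\eta\ta^3 .
\]
\item $0\le\mathcal E(\gamma)-L\bigl(\frac12\sin^4\ta+M^2/2\beta\bigr)\le26\ta^2$.
\end{enumerate}
\end{theorem}

We compare $\gamma$ with the curve made of a uniform ply and two copies of its own best end loop. In this way we never need to know the optimal shape of a loop.

\begin{lemma}\label{glue}
Let $B\ge1$, and let $\ta$ be small, depending also on $B$. Let $A$ be an arc with $E(A)\le\frac{5\pi}2\sqrt{2f}$. Suppose that its two ends are prolonged by graphs $z_1,z_2$ over $-1/B\le\xi\le0$, with $H^2$-norms at most $B$, and that the prolonged arc is thick. Let $\hat A$ be $A$ closed by the chord at $\xi=0$. Then $\hat A$ is an unknot. For all $L\geq L_1(\ta,B)$ there is a thick unknot $\gamma^*$ of length $L$ such that
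\[
G(\gamma^*)\le2\bigl(E(A)-2\pi M\Wr(\hat A)\bigr)+C_B\ta^3,\qquad |2\pi\Wr(\gamma^*)-L\sin\ta\cos\ta|\le C(\ta,B).
\]
If $A$ is prolonged by one half of a regular segment, then $C_B$ may be replaced by $C\ep$.
\end{lemma}

\begin{proof}
First dilate by $1+\ep\ta$. This changes $E(A)$ by at most $C\ep\ta^3$, preserves $\Wr(\hat A)$, and leaves room to increase the curvature by $C_B\ta^2$.

Let $u=\frac12(z_2-z_1)$, so that $|u|\ge1$. Choose a smooth unit vector $\tilde u(\xi)$ within the angle $\pi/4$ of $u$, with $C^2$-norm at most $C_B$, and put $\tau=1$. Going towards negative $\xi$, modify and extend the graphs in four consecutive stages, the first two of which lie within the given interval.
\begin{enumerate}
\item Displace $z_1,z_2$ by $\mp\zeta\tilde u$, where the cut-off $\zeta$ rises from $0$ to $\tau$. Afterwards $|u|\ge1+\tau/2$.
\item By another cut-off, blend each graph into a smooth approximation of itself.
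\item Join these smooth graphs to the graphs $\mp(1+\tau)e^{ix\tan\ta}$.
\item Let the factor $1+\tau$ decrease to $1$, and continue as the uniform ply.
\end{enumerate}
In stages 2 and 3 we keep $|u|\ge1+\tau/4$. The whole transition has $\xi$-length and $H^2$-norms at most $C_B$. For half a regular segment, take instead $\tilde u=e^{ix\tan\ta}$ and $\tau$ a large absolute multiple of $\ep$, and blend directly into $\mp(1+\tau)\tilde u$. The transition then has $\xi$-length at most $10$ and stays within $C\ep$ of the uniform ply in $H^2$.

The curvature remains at most $1$. For the distance condition between the two graphs, only points whose $x$-coordinates differ by at most $2$ matter. In stages 1 and 4 such points have been pushed apart from a thick configuration. In stages 2 and 3 their distance is at least $2+\tau/2-o(1)$. By~\eqref{control}, the parts of $A$ within arclength $1/\ta$ of its ends continue the graphs into $x>0$ with slope $o(1)$, so the same argument covers them.

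The new graphs lie within $C_B$ of the negative $x$-axis. Suppose that some other point of $A$ came within $C_B+2$ of this half-line. Consider the polygon inscribed in $A$ whose vertices are this point, the two ends, and the two points at arclength $1/\ta$ from the ends. It nearly reverses direction three times, so $\TC(A)\ge3\pi-o(1)$. This contradicts $\TC(A)\le5\pi/2$. Hence $A$ keeps clear of the new graphs and of the band of chords between them. Also $\hat A$ is embedded and has total curvature at most $7\pi/2+o(1)<4\pi$. It is unknotted by the F\'ary--Milnor theorem~\cite{Milnor}.

Stop the ply at the chord where the total length is $L/2$. Adjoin the image of the curve under the rotation by $\pi$ about that chord, which preserves the uniform ply. For large $L$ the halves lie on opposite sides of a plane, and the result is a thick unknot $\gamma^*$. Apply~\eqref{bilinear} to the chord of $\hat A$ and its image. Here $\lambda=0$, since the band is not pierced and the loops are separated by a plane. With~\eqref{CWF} we get
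\[
2\pi\Wr(\gamma^*)=4\pi\Wr(\hat A)-\Tw(\text{graphs})+o(1).
\]
On the uniform ply $E+M\Tw=0$. On a transition, \eqref{twist} and~\eqref{paraxial} give $E+M\Tw=\ta^3\bigl(\int g-4\Delta\phi+o(1)\bigr)$. This is at most $C_B\ta^3$, and at most $C\ep\ta^3$ in the regular case. The bound on $G(\gamma^*)$ follows.

The quantity $2\pi\Wr(\gamma^*)-L\sin\ta\cos\ta$ does not depend on $L$. For $L=L_1$ it is bounded by Theorem~\ref{ineq}, applied to $\gamma^*$ and to its mirror image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By~\eqref{split} and minimality, $G(\gamma)\le G(\gamma^*)+\ep\ta^3$ for each of the curves $\gamma^*$ used below, provided that $L$ is large.

\emph{Step 1: the energy.} Join two parallel half-lines at distance $4$ by a planar loop of three circular arcs of radius $(2f)^{-1/2}$. The arcs turn through $-\psi$, $\pi+2\psi$ and $-\psi$, with $\psi<\pi/3$. This loop has $E\le\frac{7\pi}3\sqrt{2f}$ and zero writhe, so Lemma~\ref{glue} gives
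\begin{equation}\label{upper}
G(\gamma)\le\mathcal E(\gamma)-L\Bigl(\frac{k^2}2+\frac{M^2}{2\beta}\Bigr)\le\frac{14\pi}3\sqrt{2f}+C\ta^3\le26\ta^2 .
\end{equation}
Since $G(\gamma)\ge0$ by Theorem~\ref{ineq}, part~4 follows. By~\eqref{lower2} we also have $E_*\le C_\ep\ta^2$. For large $L$ there must then be simple cells, and hence at least two leaves.

\emph{Step 2: there are exactly two leaves.} In each leaf $\Gamma$ choose an innermost active pair, and let $A_\Gamma\subset\Gamma\cap\gamma$ be the arc between its two members. If there is no active pair, let $A_\Gamma=\Gamma\cap\gamma$. The arc $A_\Gamma$ contains no active arc, satisfies $E(A_\Gamma)\ge\ta^2$, and is prolonged as in Lemma~\ref{glue} with $B=C_\Lambda$. Let $A$ be one of these arcs with least energy.

The active pairs of all exceptional cells have total energy at most $E_*-2E(A)$. Hence \eqref{lower}, \eqref{waste} and~\eqref{tree} give
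\begin{equation}\label{two}
G(\gamma)\ge2E(A)+c_\ep\bigl(E_*-2E(A)\bigr)-C_\ep\ta^2/\Lambda .
\end{equation}
Comparison with~\eqref{upper} shows that $E(A)\le\frac{7\pi}3\sqrt{2f}+C_\ep\ta^2/\Lambda$. For large $\Lambda$, Lemma~\ref{glue} therefore applies to $A$ and to its mirror image. One of them has non-negative writhe, so $G(\gamma)\le2E(A)+C_\Lambda\ta^3$. Now~\eqref{two} yields
\[
E_*\le2E(A)+C_\ep\ta^2/\Lambda .
\]
Every leaf has energy at least $E(A)\ge\ta^2$. So there are exactly two leaves $\Gamma_1,\Gamma_2$, and
\begin{equation}\label{leaf}
E(\Gamma_j)\le E(A)+C_\ep\ta^2/\Lambda\le\tfrac{12\pi}5\sqrt{2f}.
\end{equation}

\emph{Step 3: there is a single chain.} The tree of cells is now a path. By~\eqref{leaf}, the regular case of Lemma~\ref{glue} applies to both leaves. They are thus unknotted, so that $W(\Gamma_j)=\Wr(\Gamma_j)$. Using the better of the two gives
\[
G(\gamma)\le\sum_{j=1,2}\bigl(E(\Gamma_j)-2\pi MW(\Gamma_j)\bigr)+C\ep\ta^3 .
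\]
Any other exceptional cell has $n(\Gamma)=2$ and $E(\Gamma)>\Lambda\ta^3$. By~\eqref{waste} it contributes at least $(\frac12c_\ep\Lambda-C)\ta^3$ to~\eqref{lower}. For large $\Lambda$ this is incompatible with the last display. Hence $\gamma$ consists of two leaves and one chain, and for this chain
\begin{equation}\label{Phi}
\Phi\le C\ep\ta^3 .
\end{equation}
We parametrize the strands by the motion used in Lemma~\ref{chain}, and add the arc of length $o(1)$ that it leaves out to the adjacent loop. Part~1 follows from~\eqref{leaf} and~\eqref{control}.

\emph{Step 4: pointwise bounds.} Put $\delta=\ep^{1/4}$. By~\eqref{Phi}, every $t$-interval of length $\delta^2/\ta$ contains a point at which
\begin{equation}\label{good}
\rho-1\le C\delta^2,\qquad|q-\sin\ta|\le C\delta\ta .
\end{equation}
By~\eqref{kin} and~\eqref{Phi}, $p$ decreases by at most $C\delta\ta$ within any interval of length $2\delta/\ta$. Suppose that $p(t_1)>C_1\delta\ta$ with $C_1$ large. Since $\rho'=p-b^2$ and $\rho\ge1$, we would have $\rho-1\ge(C_1-C)\delta^2$ throughout $[t_1+\delta/\ta,t_1+2\delta/\ta]$, contradicting~\eqref{good}. Going backwards in $t$ excludes $p(t_1)<-C_1\delta\ta$. Near the ends of the chain the same bounds follow from~\eqref{regular}. Thus $|p|\le C\delta\ta$ everywhere.

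Now $\sin\alpha=|w|=(p^2+q^2)^{1/2}$ and $|w'|\le k+C|R|$. Together with~\eqref{good} this gives $\rho-1\le C\delta^2$ and $|\alpha-\ta|\le C\delta\ta$ everywhere. In particular $|q|\ge\ta/2$, so $\chi=\frac12e\cdot(T_1\times T_2)$ never vanishes. It is positive by~\eqref{good}. This proves part~2 when $\ep$ is small in terms of $\eta$.

With these bounds $|p'|\le C(\ta^2+|R|)$, and~\eqref{parts} gives $\ta^2\int p^2\le C\delta\ta^3$. Since $|\alpha-\ta|\le C(|p|+|q-\sin\ta|)$, part~3 follows from~\eqref{Phi}.
\end{proof}

\section{Large link density}\label{large}

A double helix of radius $\rho\ge1$ and angle $\alpha$, closed by end loops of bounded length, has $2\pi\Wr/L\to\sin\alpha\cos\alpha/\rho\le1/2$ as $L\to\infty$. The following result therefore shows that the smallness condition in Theorem~\ref{main} cannot be removed.

\begin{theorem}
If $\sigma>1+17/\beta$ and $L$ is large, then every minimizer has $2\pi\Wr(\gamma)/L>0.55$.
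\end{theorem}

\begin{proof}
Consider the right-handed helix $(\cos t,\sin t,ht)$ with $h=0.4$, whose speed is $v=\sqrt{1.16}$. Its curvature is less than $1$. Points at least $\pi$ apart along it have parameter difference $t\ge2.9$ and squared distance $2-2\cos t+h^2t^2$. This exceeds $4.5$. For $t\le\pi$ and $t\ge2\pi$ that is immediate, and in between it follows from $2-2\cos t\ge4(2\pi-t)^2/\pi^2$.

Wrap $N$ turns of the helix around a circle of radius $hN$. For large $N$ this gives a thick torus curve of type $(1,N)$, which is unknotted. A dilation by a factor $1+O(1/N)$, at least $1$, adjusts its length to any large $L$. With the normal of the torus as framing, $\Lk=N$, and the twist per turn tends to $2\pi h/v$. By~\eqref{CWF},
\[
\frac{2\pi\Wr}L\longrightarrow\frac{1-h/v}v\in(0.58,0.59).
\]
The minimal energy per unit length is therefore at most $\frac12+\frac\beta2(\sigma-0.58)^2$. For $\sigma>1+17/\beta$ this is less than $\frac\beta2(\sigma-0.55)^2$.
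\end{proof}

\end{document}
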